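\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\newcommand{\kn}[1]{\|#1\|_*}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\def\cqfd{\mbox{}\nolinebreak\hfill$\Box$\medbreak\par}
\newenvironment{pf}{\noindent\textbf{Proof:}}{\cqfd}

\title{On the rigidity of complex hyperbolic lattices of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We study representations of lattices of $PU(n,1)$ in $PU(m,1)$, for
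  $n$ large and $m$ up to an exponential function of $n$. We show that
  every discrete faithful representation preserves a totally geodesic
  complex hyperbolic $n$-space. More generally, we show that an
  equivariant holomorphic map between the corresponding balls is
  either a totally geodesic embedding, or has exponentially small
  Toledo invariant. Finally, we give a lower bound for the index of a
  subgroup that maps onto a non-Abelian free group.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove a rigidity theorem for
homomorphisms from lattices in $PU(n,1)$ to $PU(m,1)$, when $n$ is
large. Recall that these lattices satisfy Mostow rigidity for
$n\geq 2$, but that Margulis superrigidity fails for them, at least in
low dimension. The classical counterexamples come from complex
reflection groups, and they are of three kinds:
\begin{itemize}
\item Galois conjugates of non-arithmetic
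  lattices~\cite{mostow},~\cite{dm},~\cite{dpp};
\item surjections with infinite kernel between lattices in
  $PU(2,1)$~\cite{mostow};
\item surjections onto Fuchsian groups, which go back to Livn\'e.
  Deraux~\cite{deraux} uses these to find explicit subgroups of small
  index in Mostow groups that map onto non-Abelian free groups.
\end{itemize}
Very little is known about how much of this persists in higher
dimension.

None of these representations is both discrete and faithful. It is
conjectured that for $n\geq 2$, a convex cocompact representation of a
cocompact lattice of $PU(n,1)$ in $PU(m,1)$ always preserves a totally
geodesic copy of the ball $\B^n$ in $\B^m$ (see the discussion
in~\cite{gwz},~\cite{hpsswz}). We prove this for large $n$, in an
exponential range of codimensions, and under weaker hypotheses.

\begin{thm}\label{thm:main}
  There are constants $c>0$ and $n_0$ with the following property. Let
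  $n\geq n_0$, let $m\leq e^{cn}$, and let $\Gamma\subset PU(n,1)$ be
  any lattice. Let $\rho:\Gamma\to PU(m,1)$ be a homomorphism with
  finite kernel and discrete image. Then there is a $\rho$-equivariant
  totally geodesic isometric embedding $\B^n\to\B^m$, which is
  holomorphic or antiholomorphic.
\end{thm}

Note that $\Gamma$ is not assumed to be arithmetic or cocompact. The
corresponding statement for real hyperbolic lattices fails in every
dimension, already for $m=n+1$, because of bending~\cite{jm}.

The closest earlier result is the theorem of Cao and
Mok~\cite{cao-mok}, which says that a holomorphic immersion between
compact ball quotients of dimensions $n\geq 2$ and $m\leq 2n-1$ is
totally geodesic. In larger codimension, the results we know of need an
extra hypothesis: that $\rho$ is close to the standard representation
(Goldman and Millson~\cite{gm}), that its volume or Toledo invariant is
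maximal (Corlette~\cite{corlette}, Burger and Iozzi~\cite{bi}, Koziarz
and Maubon~\cite{km}), that its limit set has minimal dimension
(Yue~\cite{yue}), or that the equivariant holomorphic map is regular
enough at the boundary~\cite{gwz},~\cite{hpsswz}.

Theorem~\ref{thm:main} follows from a result about arbitrary
representations. We write $\omega$ for the invariant K\"ahler form of a
ball, with the same curvature in all dimensions. If $f:\B^n\to\B^m$ is
a holomorphic map which is equivariant for some homomorphism
$\Gamma\to PU(m,1)$, its {\bf normalized Toledo invariant} is
$$
t(f)=\frac{\int_X f^*\omega\wedge\omega^{n-1}}{\int_X\omega^n},
\qquad X=\Gamma\backslash\B^n.
$$
By the Schwarz lemma $0\leq t(f)\leq 1$, and $t(f)=1$ if and only if
$f$ is a totally geodesic isometric embedding.

\begin{thm}\label{thm:gap}
  Let $n\geq n_0$ and $m\leq e^{cn}$. Let $f:\B^n\to\B^m$ be a
  holomorphic map which is equivariant for a representation of a
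  lattice of $PU(n,1)$. Then either $f$ is a totally geodesic isometric
  embedding, or $t(f)\leq e^{-cn}$.
\end{thm}

\begin{cor}\label{cor:maps}
  For $n\geq n_0$ and $m\leq e^{cn}$, the following maps are totally
  geodesic:
  \begin{enumerate}
  \item every proper holomorphic map $\B^n\to\B^m$ which is
    equivariant for a representation of a lattice;
  \item every $\pi_1$-injective holomorphic map from a complex
    hyperbolic $n$-manifold of finite volume to a complex hyperbolic
    $m$-manifold (both complete).
  \end{enumerate}
\end{cor}

The case $m=1$ of Theorem~\ref{thm:gap} restricts the analogues in high
dimension of the subgroups found in~\cite{deraux}. We write $\lambda_1$
for the first positive eigenvalue of the Laplacian.

\begin{cor}\label{cor:large}
  There is an absolute constant $C$ with the following property. Let
  $X=\Gamma\backslash\B^n$ be a smooth compact ball quotient with
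  $n\geq n_0$. If a finite index subgroup $H\subset\Gamma$ maps onto a
  non-Abelian free group, then
  $[\Gamma:H]\geq\lambda_1(X)\,e^{cn}/(Cn)$.
\end{cor}

We point out the limits of these results. Our constant $c$ is very
small, and we prove nothing in low dimension. We are not able to
exclude the values $0<t(f)\leq e^{-cn}$, so we do not decide whether
lattices of high dimension can be large. Some restriction on $m$ is
needed for the method, since Monod~\cite{monod} has constructed actions
of $PU(n,1)$ on the infinite-dimensional ball that realize every value
$0<t<1$.

The proof plays the positivity of certain averages of four-fold
products against their symmetry under permutations. This is the idea of
the conformal bootstrap, which was applied to real hyperbolic manifolds
by Bonifacio~\cite{bonifacio} and by Kravchuk, Maz\'a\v{c} and
Pal~\cite{kmp}. The polynomial with approximate double zeros in
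section~\ref{sec:poly} is inspired by the functionals of
Maz\'a\v{c}~\cite{mazac}. This method shows that $t(f)$ is
exponentially close to $0$ or to $1$ (section~\ref{sec:coarse}). In
order to get exact rigidity, we apply the same inequality a second
time, after magnifying the difference between $f$ and an isometry by a
factor that depends on the base point (section~\ref{sec:fine}).

\section{Background on holomorphic maps between balls}

\subsection{Complex hyperbolic space}

We write $G=PU(n,1)$, $\Sp$ for the unit sphere in $\C^n$ with its
invariant probability measure, and $\dist$ for the distance of
holomorphic sectional curvature $-1$. We assume $n\geq 20$ throughout.

A {\bf kernel} is a function $k(z,w)$ which is holomorphic in $z$ and
satisfies $k(w,z)=\overline{k(z,w)}$ and $k(z,0)=0$. Its {\bf
  diastasis}, in the sense of Calabi, is
$$
D_k(z,w)=k(z,z)+k(w,w)-k(z,w)-k(w,z).
$$
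The basic example is $k_0=-\log(1-\kappa_0)$, where
$\kappa_0(z,w)=\inn{z}{w}$. Note that
\begin{equation}\label{eq:beta}
k_0(z,w)=\inn{\beta(z)}{\beta(w)},\qquad
\beta(z)=\bigoplus_{j\geq 1}\frac{z^{\otimes j}}{\sqrt j}.
\end{equation}
Its diastasis is
$$
\ell(z,w)=D_{k_0}(z,w)=|\beta(z)-\beta(w)|^2
=2\log\cosh\left(\tfrac12\dist(z,w)\right).
$$
We normalize the K\"ahler form as $\omega=i\partial\bar\partial k_0(z,z)$,
and we use it to take traces and norms of tensors. We set
$$
\Delta=(1-|z|^2)\sum_{j,l}(\delta_{jl}-z_j\bar z_l)\partial_j\bar\partial_l,
\qquad T=-\frac1n\Delta.
$$
We see radial functions either as functions of $\ell=\ell(z,0)$ or of
$x=|z|^2=1-e^{-\ell}$. On such functions we have
\begin{equation}\label{eq:radial}
T=-\partial_\ell-\frac1n(1-e^{-\ell})\partial_\ell^2.
\end{equation}
If $R$ is a polynomial and $h$ is a smooth function near $0\in\B^n$, we
write
$$
R[h]=(R(T)h)(0).
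$$

\subsection{Spherical functions}

For $y\geq 0$, let $\varphi_y$ be the radial function with
$T\varphi_y=y\varphi_y$ and $\varphi_y(0)=1$. Write $ny=s(n-s)$, where
$s\in[0,n/2]$ or $s\in n/2+i\R_+$. Then $|s|^2\leq ny$, and
$y\leq s\leq 2y$ if $s$ is real. We have (see section~4.2
of~\cite{rudin})
\begin{equation}\label{eq:spherical}
\varphi_y=\int_\Sp\left(\frac{1-|z|^2}{|1-\inn{z}{w}|^2}\right)^s dw
=(1-x)^s\sum_{j\geq 0}\frac{(s)_j^2}{j!\,(n)_j}x^j,
\end{equation}
where $(s)_j=s(s+1)\cdots(s+j-1)$. The integral is invariant under
$s\mapsto n-s$. Write
$$
\varphi_y=\sum_{j\geq 0}p_j(y)(-\ell)^j.
$$
By~\eqref{eq:radial}, $p_j$ is a real polynomial of degree $j$ with
leading coefficient $n^j/(j!(n)_j)$. Since
$\varphi_y=1-y\ell+O(y^2)$, we have $p_1=y$, and $y^2$ divides $p_j$
for $j\geq 2$. For every power series $H=\sum H_j(-\ell)^j$ we have
\begin{equation}\label{eq:coeff}
p_j[H]=H_j.
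\end{equation}
Indeed, both sides are linear in the $j$-jet of $H$, they agree on all
the $\varphi_y$, and the $j$-jets of the $\varphi_y$ span the space of
$j$-jets.

\subsection{Equivariant maps}

We now fix a lattice $\Gamma\subset G$ and an equivariant holomorphic
map $f:\B^n\to\B^m$, and we write $t=t(f)$, $\delta=1-t$. By Selberg's
lemma we may assume that $\Gamma$ is torsion-free.

For $g\in G$, let $f^g=h\circ f\circ g$, where $h\in PU(m,1)$ is chosen
so that $f^g(0)=0$. Up to composition with an element of $U(m)$, this
map depends only on $\Gamma g$. We see $f^g$ as a random map, and we
write $\E$ for the mean over $\Gamma\backslash G$. Until
section~\ref{sec:applications} we write $f$ for $f^g$, and we set
$$
\kappa(z,w)=\inn{f(z)}{f(w)},\qquad k=-\log(1-\kappa),\qquad
\sigma=k-k_0,
$$
$$
D=D_k=\ell(f(z),f(w)),\qquad W=-D_\sigma=\ell-D.
$$
Let $a(\zeta)$ be the ratio $f^*\omega/\omega$ along the disk
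$\zeta\mapsto\zeta e_1$, and let $a=a(0)$. The Schwarz lemma gives
$W\geq 0$ and $0\leq a(\zeta)\leq 1$. By the Cauchy estimates, all
derivatives of $f^g$ are locally bounded independently of $g$, so $\E$
commutes with differentiation.

The measure on $\Gamma\backslash G$ is invariant, so the law of
$a(\zeta)$ does not depend on $\zeta$, and the law of $D(z,w)$ depends
only on $\ell(z,w)$. We have $\E a=t$, and
\begin{equation}\label{eq:mean}
\E D=t\ell,
\end{equation}
because $\E D(z,0)$ is a radial function that vanishes at $0$ and has
Laplacian $nt$. The next lemma is the symmetry on which the proof is
based.

\begin{lem}\label{lem:even}
  Near $\ell=0$, $\E D^2$ and $\E W^2$ are even power series in
  $\ell$. Their terms of order $2$ are $(\E a^2)\ell^2$ and
  $\E(1-a)^2\ell^2$ respectively.
\end{lem}

\begin{pf}
  The function $\E k(z,z)^2$ is radial and real analytic, so
  $\E D^2=H(\ell)$ for a convergent power series
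  $H=(\E a^2)\ell^2+\cdots$. Consider
  $$
  \tilde D=k(z_1,w_1)+k(z_2,w_2)-k(z_1,w_2)-k(z_2,w_1),
  $$
  and define $\tilde\ell$ in the same way from $k_0$. Near the origin,
  $\E\tilde D^2$ and $H(\tilde\ell)$ are holomorphic in
  $z_1,z_2,\bar w_1,\bar w_2$. They agree when $w_1=z_1$ and
  $w_2=z_2$, so they are equal. Exchanging $w_1$ and $w_2$ changes the
  signs of $\tilde D$ and $\tilde\ell$, hence $H$ is even. Finally
  $\E W^2=H(\ell)+(1-2t)\ell^2$ by~\eqref{eq:mean}.
\end{pf}

\section{Consequences of the Hodge index theorem}

The second inequality below says that $1-a$, whose mean is $\delta$,
cannot be concentrated on a small part of $X$.

\begin{prop}\label{prop:hodge}
  We have $t\delta\leq 2\,\E\, a(1-a)$ and
  $\E(1-a)^2\leq 12\,\delta^2$.
\end{prop}

\begin{pf}
  Consider the closed form $\xi=\omega-f^*\omega$ on $X$. In a unitary
  frame it is a Hermitian matrix with eigenvalues in $[0,1]$. We write
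  $u=\tr\xi$ and $|\xi|^2=\tr\xi^2$, so that $\E u=n\delta$ and
  $|\xi|^2\leq\min(u,u^2)$. Averaging over unit vectors gives
  \begin{equation}\label{eq:avg}
    n(n+1)\,\E(1-a)^2=\E(u^2+|\xi|^2).
  \end{equation}
  Recall that
  $n(n-1)\,\xi^2\wedge\omega^{n-2}=(u^2-|\xi|^2)\,\omega^n$. The form
  $\xi$ is bounded, and $X$ is complete of finite volume. By $L^2$
  Hodge theory (see section~1 of~\cite{gromov}), $\xi$ is the sum of a
  harmonic $(1,1)$-form and an $L^2$ limit of differentials of compactly
  supported forms. The latter does not contribute to
  $\int\xi^2\wedge\omega^{n-2}$. The trace of the harmonic part is an
  $L^2$ harmonic function, hence it is the constant $n\delta$. This
  gives the Hodge index inequality
  \begin{equation}\label{eq:index}
    I:=\E(u^2-|\xi|^2)\leq n(n-1)\delta^2.
  \end{equation}
  It follows that $(n+1)\E(1-a)^2\leq(n-1)\delta^2+2\delta$. Since
  $\E(1-a)^2=\delta-\E\,a(1-a)$, we get
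  $\E\,a(1-a)\geq\frac{n-1}{n+1}t\delta$, which proves the first
  inequality.

  For the second one we use a Bochner formula. Let $f_j$, $f_{jl}$
  denote the covariant derivatives of $f$ in a unitary frame, so that
  $\xi_{jl}=\delta_{jl}-\inn{f_j}{f_l}$, and let
  $\Pi_{jl}=\sum_p\inn{f_{jp}}{f_{lp}}$. The Ricci identity reads
  $\nabla_{\bar l}f_{jp}=-\xi_{jl}f_p-\xi_{pl}f_j$. Differentiating
  $n-u=\sum_p|f_p|^2$ twice, we get the matrix identity
  \begin{equation}\label{eq:bochner}
    \Pi=(n+1-u)\xi-\xi^2-\partial\bar\partial u.
  \end{equation}
  All these tensors are bounded, together with their derivatives, so we
  may integrate by parts. First pair~\eqref{eq:bochner} with the
  non-negative matrix $u-\xi$. Since
  $\int\partial\bar\partial u\wedge\xi\wedge\omega^{n-2}=0$, we get
  $$
  \E\tr(\Pi(u-\xi))\leq(n+1)I
  $$
  (compare the Chern form computations in~\cite{cao-mok}). Next
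  multiply the trace of~\eqref{eq:bochner} by $u$. Since
  $|\xi|^2\leq u$ and $\E(u\Delta u)\leq 0$, we get
  $$
  \E(u\tr\Pi)\geq\E(n-u)u^2.
  $$
  Now choose a frame where $\xi$ is diagonal, with entries $\xi_j$.
  Parseval's formula on the disk through $e_j$ gives
  $|f_j|^2+\frac14|f_{jj}|^2\leq 1$, that is $|f_{jj}|^2\leq 4\xi_j$.
  Therefore
  $$
  \tr(\Pi(u-\xi))=\sum_{j,p}|f_{jp}|^2\left(u-\frac{\xi_j+\xi_p}{2}\right)
  \geq\frac u2\sum_{j\neq p}|f_{jp}|^2\geq\frac u2(\tr\Pi-4u).
  $$
  The last three inequalities give $\E(n-4-u)u^2\leq 2(n+1)I$. By
  separating the cases $u\leq 2$ and $2\leq u\leq n$, we see that
  $u^3\leq 2u^2+2n(u^2-|\xi|^2)$. Hence $(n-6)\E u^2\leq(4n+2)I$, and
  $\E u^2\leq 6n^2\delta^2$ by~\eqref{eq:index}. The result then
  follows from~\eqref{eq:avg}.
\end{pf}

From now on $C,C_0,C_1,\dots$ denote absolute constants, and the value
of $C$ may change from line to line. Let $\sigma_{jl}$ be the part of
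$\sigma$ of degree $j$ in $z$ and $l$ in $\bar w$.

\begin{cor}\label{cor:coeff}
  For all $z,w\in\Sp$ and $j,l\geq 1$, we have
  $\E|\sigma_{jl}(z,w)|^2\leq C\,4^{j+l}\delta^2$.
\end{cor}

\begin{pf}
  The function $\zeta\mapsto W(\zeta e_1,0)$ is non-negative and
  vanishes at $0$, and
  $\partial_\zeta\bar\partial_\zeta W=(1-a(\zeta))/(1-|\zeta|^2)^2\geq 0$.
  By Green's formula, its mean on the circle $|\zeta|=9/10$ is the
  integral of $1-a(\zeta)$ against a fixed finite measure. By the
  Poisson formula, its values for $|\zeta|\leq 4/5$ are at most $17$
  times this mean. Proposition~\ref{prop:hodge} then gives
  $\E W^2\leq C\delta^2$ for $\ell\leq\log(25/9)$, which covers all
  pairs of points of norm at most $1/2$. Now
  $$
  2\re\sigma(z,w)=W(z,w)-W(z,0)-W(w,0),
  $$
  and for $z,w\in\Sp$, $2^{-j-l}\sigma_{jl}(z,w)$ is a Fourier
  coefficient of the function
  $(\alpha,\alpha')\mapsto 2\re\sigma(e^{i\alpha}z/2,e^{i\alpha'}w/2)$.
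\end{pf}

\section{A family of polynomials}\label{sec:poly}

We fix a number $L\geq 40$, which will be chosen in
section~\ref{sec:end}, and we assume that $n$ is large in terms of
$L$. We choose an odd integer $N=2r+1$ with
$$
\tfrac19 e^{-L}n\leq N\leq\tfrac18e^{-L}n,
\qquad\textrm{and we set }\varepsilon=L^{-N}.
$$
We write $U\lesssim V$, or $U=\mathcal{O}(V)$, if $|U|\leq C^NV$ for an
absolute constant $C$. It is important that $C$ {\bf does not depend on
  $L$}. Since $n$ is large, we have $2L\leq 2^N$ and $n\leq 2^N$, so
fixed powers of $n$ can be ignored in such estimates. On the other
hand, every fixed power of $\varepsilon$ will beat the factor $C^N$
when $L$ is large enough.

\begin{prop}\label{prop:poly}
  There are real polynomials $P,A,B$, a complex polynomial $Q$ and a
  number $0\leq\eta\lesssim\varepsilon^{1/3}$ with the following
  properties.
  \begin{enumerate}
  \item $A^2+yB^2+Q\bar Q=P+\eta y^2$, and $P[H]=0$ for every even power
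    series $H(\ell)$.
  \item Each of $A,B,Q$ has the form $\sum_{j=1}^rc_j(y/N)^j$, with
    $\sum|c_j|\lesssim 1$.
  \item $\re Q(y)\geq-\eta$ for all $y\geq 0$, and
    $\re Q(y)\geq\dist(s,\Z)^3-\eta$ if $s\in[0,4]$.
  \item $Q[e^{-\ell}]=\mathcal{O}(\varepsilon)$ and
    $Q[\ell e^{-\ell}]=-2\pi i+\mathcal{O}(\varepsilon)$.
  \end{enumerate}
\end{prop}

\begin{pf}
  We first locate the roots of $p_j$, for $1\leq j\leq N$. Let $T_j$ be
  the operator on polynomials in $\ell$ of degree $<j$ obtained by
  applying $T$ and then truncating. If $y\in\C$ is a root of $p_j$,
  then $\sum_{l<j}p_l(y)(-\ell)^l$ is an eigenvector of $T_j$ with
  eigenvalue $y$. Give $\sum c_l\ell^l$ the norm $\sum|c_l|L^l$. By~\eqref{eq:radial},
  the norm of $T_j$ is at most $j/L+e^Lj^2/(nL^2)$, so $|y|\leq 2N/L$.

  In the rest of the proof we take $y\geq 0$, we let $b$ be an integer
  with $N/3\leq b\leq N$, and we write
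  $$
  \theta=\frac1L+\frac yN.
  $$
  The leading coefficient of $p_j$ lies between $2^{-j}/j!$ and $1/j!$,
  so we have
  \begin{equation}\label{eq:pj}
    |p_j|\leq\frac{(2N\theta)^j}{j!},\qquad |p_b|\leq(17\theta)^b,\qquad
    p_b\geq\left(\frac\theta5\right)^b-\left(\frac{86}{L}\right)^b.
  \end{equation}
  For the last inequality, note that if $y\geq 4N/L$ then
  $p_b\geq(y/4)^b/b!\geq(\theta/5)^b$, and that otherwise
  $\theta\leq 5/L$.

  Now consider
  $$
  S_b=-\sum_{2\leq j<b}j(-2\pi i)^{j-1}p_j.
  $$
  By~\eqref{eq:coeff}, $S_b[H]$ is what we get from $H'(2\pi i)-H'(0)$
  when we replace $H$ by its Taylor polynomial of degree $b-1$. Set
  $M(y)=y(1-e^{-2\pi is})$ for $y\leq N/40$, and $M(y)=0$ for
  $y>N/40$. We claim that
  \begin{equation}\label{eq:monodromy}
    |S_b-M|\leq(C_0\theta)^b.
  \end{equation}
  If $y>N/40$, then $40\theta>1$ and~\eqref{eq:pj} gives
  $|S_b|\leq\sum_{j<b}(8\pi N\theta)^j/j!\leq e^N(40\theta)^b$. If
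  $y\leq N/40$, then $s$ is real, $s\leq 2y$ and $\theta\leq 1/20$.
  Consider the entire function
  $$
  \psi(\ell)=e^{-s\ell}\sum_{j=0}^N\frac{(s)_j^2}{j!\,(n)_j}(1-e^{-\ell})^j,
  $$
  which has the same $N$-jet as $\varphi_y$ by~\eqref{eq:spherical}. We
  have $\psi(\ell+2\pi i)=e^{-2\pi is}\psi(\ell)$ and $\psi'(0)=-y$, so
  $\psi'(2\pi i)-\psi'(0)=M(y)$. For $|\ell|\leq 1/\theta\leq L$ we have
  $$
  |\psi|\leq e^{2N}\exp(8N^2e^L/n)\leq e^{3N}.
  $$
  The Cauchy estimates then give
  $|S_b-M|\leq e^{3N}\sum_{j\geq b}(4\pi\theta)^j$, which
  proves~\eqref{eq:monodromy}.

  We define
  $$
  Q=S_r+(5C_0)^rp_r.
  $$
  By~\eqref{eq:pj} and~\eqref{eq:monodromy}, there is a $C_1\geq 1$
  such that
  $$
  \re Q\geq\re M-(C/L)^r,\qquad |Q|\leq|M|+(C_1\theta)^r.
  $$
  For $y\leq N/40$ we have $\re M=2y\sin^2(\pi s)\geq\dist(s,\Z)^3$, so
  part~(3) holds with $\eta=C^N\varepsilon^{1/3}$. For $H=e^{-\ell}$
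  and $H=\ell e^{-\ell}$, the number $H'(2\pi i)-H'(0)$ is equal to $0$
  and $-2\pi i$ respectively, and it differs from $Q[H]$ by
  $\mathcal{O}(1/r!)$. Since $n$ is large, this gives part~(4).

  Next we define
  $$
  P=N\re S_N+C_2^Np_N,\qquad C_2=10(C_0+C_1).
  $$
  This is a combination of the $p_j$ with $j$ odd, so $P[H]=0$ for even
  $H$. We have $2|M|^2=4y\re M\leq N\re M$ and $\theta\geq 1/L$, hence
  $$
  |Q|^2\leq N\re M+(2C_1\theta)^N,\qquad
  N\re S_N\geq N\re M-(2C_0\theta)^N.
  $$
  By~\eqref{eq:pj}, it follows that $P-|Q|^2\geq-C^N\varepsilon$ for all
  $y\geq 0$.

  Recall that a polynomial of degree at most $N$ which is
  $\mathcal{O}(1)$ on $[1,N]$ has the form $\sum c_j(y/N)^j$ with
  $\sum|c_j|\lesssim 1$ (expand it in the Chebyshev polynomials of that
  interval). This applies to $P$ and $Q$. Both are divisible by $y^2$,
  so $P-Q\bar Q=y^2R$, where $R'=\mathcal{O}(1)$ on $[0,1]$. We have
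  $R\geq-C^N\varepsilon^{1/3}$ for $y\geq\varepsilon^{1/3}$, hence also
  for all $y\geq 0$, with a larger $C$. After increasing $\eta$, the
  polynomial $P+\eta y^2-Q\bar Q$ is therefore non-negative on
  $[0,\infty[$.

  By the Markov-Luk\'acs theorem it can be written as $A^2+yB^2$, with
  $A,B$ real of degree at most $r$. It is divisible by $y^2$, so
  $A(0)=B(0)=0$. Finally $A$ and $B$ are $\mathcal{O}(1)$ on $[1,N]$,
  which gives part~(2).
\end{pf}

\section{A quadratic form on kernels}

Let $h(z,w)$ be real analytic near the origin of $\C^n\times\C^n$, and
let $h_{jl}$ be its homogeneous part of real degree $j$ in $z$ and $l$
in $w$. We set
$$
\|h\|=\sum_{j,l\leq 2N}\|h_{jl}\|_{L^2(\Sp\times\Sp)},\qquad
\kn{h}=\|h(z,w)\|+\|h(z,z)\|.
$$
Gaussian hypercontractivity says that $\|p\|_4\leq 3^{d/2}\|p\|_2$ for
every polynomial $p$ of degree $d$ in Gaussian variables (see chapter~5
of~\cite{janson}). Using polar coordinates, we get
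$\|h_{jl}\|_4\leq 3^{(j+l)/2}\|h_{jl}\|_2$ on $\Sp\times\Sp$. By the
Minkowski inequality, this also holds for vector-valued polynomials. In
particular
\begin{equation}\label{eq:algebra}
\|hh'\|\lesssim\|h\|\,\|h'\|,\qquad\kn{hh'}\lesssim\kn{h}\kn{h'}.
\end{equation}

We define a linear form by
$$
\Lambda(h)=\Big(A(T_z)A(T_w)+Q(T_z)\bar Q(T_w)
+\frac1n\sum_{j=1}^n\partial_{z_j}\partial_{\bar w_j}B(T_z)B(T_w)\Big)h\,\Big|_{z=w=0}.
$$
It is invariant under the diagonal action of $U(n)$. If $v$ is a real
analytic map to a Hilbert space, then
\begin{equation}\label{eq:positive}
\Lambda\big(\inn{v(z)}{v(w)}\big)=|A[v]|^2+|Q[v]|^2
+\frac1n\sum_j|\partial_jB(T)v(0)|^2\geq|Q[v]|^2.
\end{equation}
On functions of $\ell(z,w)$, both $T_z$ and $T_w$ act
by~\eqref{eq:radial}. Since $\ell=|z-w|^2+\cdots$, the value of
$\frac1n\sum\partial_{z_j}\partial_{\bar w_j}H(\ell)$ at the origin is
$-H'(0)=(TH)(0)$. Hence $\Lambda(H(\ell))=(P+\eta y^2)[H]$ by
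Proposition~\ref{prop:poly}. Note that $y^2=\frac{2(n+1)}{n}p_2$, so we
get
\begin{equation}\label{eq:even}
\Lambda(H(\ell))=\frac{2(n+1)}{n}\,\eta H_2
\qquad\textrm{if $H=H_2\ell^2+H_4\ell^4+\cdots$ is even.}
\end{equation}

\begin{lem}\label{lem:bounded}
  We have $\Lambda(h)\lesssim\|h\|$. If $h$ depends only on $z$, then
  $Q[h]\lesssim\|h\|$.
\end{lem}

\begin{pf}
  Let $h=\sum h_l$ be a function of $z$, decomposed into homogeneous
  parts. Since $T$ commutes with $U(n)$, $T^bh(0)$ depends only on the
  radial part $\sum_p(\int_\Sp h_{2p})x^p$, and $\partial_jT^bh(0)$
  depends only on $\sum_p(n\int_\Sp h_{2p+1}\bar z_j)z_jx^p$. We have
  \begin{align*}
  \Delta(x^p)&=(1-x)\big(p(p+n-1)x^{p-1}-p^2x^p\big),\\
  \Delta(z_jx^p)&=z_j(1-x)\big(p(p+n)x^{p-1}-p(p+1)x^p\big).
  \end{align*}
  Hence for $b\leq r$ only the terms with $p\leq r$ matter. On these
  terms, $T/N$ multiplies the sum of the moduli of the coefficients by
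  at most $C$. Now use Proposition~\ref{prop:poly}(2), in each
  variable.
\end{pf}

For two kernels $k',k''$, we set
$$
\Ic(k',k'')=\re\Lambda(D_{k'}D_{k''}),\qquad\Ic(k')=\Ic(k',k').
$$

\begin{prop}\label{prop:form}
  \begin{enumerate}
  \item $\Ic(k',k'')\lesssim\kn{k'}\kn{k''}$.
  \item $\Ic(k_0)\leq 4\eta$, $\E\,\Ic(k)\leq 4\eta$ and
    $\E\,\Ic(\sigma)\leq 48\eta\delta^2$.
  \item Suppose $k'=\inn{F(z)}{F(w)}$, where $F$ is a holomorphic map to
    a Hilbert space with $F(0)=0$. Let $F_1$ be the orthogonal
    projection of $F$ to a subspace of dimension $d$. Then
    $\Ic(k')\geq\frac1d\left|Q\left[|F_1|^2\right]\right|^2$.
  \item $\Ic(k_0,k')\lesssim\varepsilon^{1/6}\kn{k'}$ for every kernel
    $k'$.
  \end{enumerate}
\end{prop}

\begin{pf}
  Part~(1) follows from~\eqref{eq:algebra} and
  Lemma~\ref{lem:bounded}. Part~(2) follows from~\eqref{eq:even},
  Lemma~\ref{lem:even} and Proposition~\ref{prop:hodge}.

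  Since $A,B,Q$ vanish at $0$, $\Lambda$ kills every function that is
  pluriharmonic in $z$ or in $w$. This removes twelve of the sixteen
  terms of $D_{k'}D_{k''}$, and $\Ic(k',k'')$ is the real part of
  \begin{equation}\label{eq:four}
    \Lambda\big(k'(z,z)k''(w,w)+k''(z,z)k'(w,w)
    +k'(z,w)k''(w,z)+k''(z,w)k'(w,z)\big).
  \end{equation}
  In the situation of part~(3), and for $k''=k'$, each of these four
  terms has the form $\inn{v(z)}{v(w)}$. For the first two $v=|F|^2$,
  and for the last two $v$ is the Hilbert-Schmidt operator $FF^*$.
  By~\eqref{eq:positive} we get
  $\Ic(k')\geq|Q[FF^*]|^2\geq|Q[F_1F_1^*]|^2$. The $d\times d$ matrix
  $Q[F_1F_1^*]$ has trace $Q[|F_1|^2]$, which proves part~(3).

  By~\eqref{eq:beta} this discussion applies to $k_0$, so
  $\Lambda(k_0(z,z)k_0(w,w))$ and $\Lambda(|k_0(z,w)|^2)$ lie in
  $[0,4\eta]$. We now bound the terms of~\eqref{eq:four} for
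  $k''=k_0$. The first two are $\mathcal{O}(\eta^{1/2}\kn{k'})$, by the
  Cauchy-Schwarz inequality for the non-negative
  form~\eqref{eq:positive}. In the last two we may replace $k'$ by its
  average under $U(n)$, which is $\sum c_j\inn{z}{w}^j$. Only the terms
  with $j\leq N$ matter, and for these $|c_j|\leq\|k'(z,z)\|$. The
  numbers $\Lambda_j=\Lambda(\inn{z}{w}^jk_0(w,z))$ are non-negative
  by~\eqref{eq:positive}, and
  $\sum\Lambda_j/j=\Lambda(|k_0|^2)\leq 4\eta$. Hence
  $|\sum c_j\Lambda_j|\leq 4N\eta\kn{k'}$. The last term is treated in
  the same way.
\end{pf}

\section{The gap for the Toledo invariant}

In this section we assume that $m\leq 2^N$, and we prove
Theorem~\ref{thm:gap}.

\subsection{Intermediate values}\label{sec:coarse}

\begin{prop}\label{prop:coarse}
  We have $t\delta\lesssim\varepsilon^{1/108}$.
\end{prop}

\begin{pf}
  Consider the function $\Phi(\ell)=\E e^{-D}$. Since
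  $D=|\beta(f(z))-\beta(f(w))|^2$, the function $\Phi(\ell(z,w))$ is
  positive definite. By the Bochner-Godement theorem (see chapter~9
  of~\cite{wolf}), there is a probability measure $\mu$ on $[0,\infty[$
  such that $\Phi=\int\varphi_y\,d\mu(y)$. Since $\Phi$ is smooth, $\mu$
  has finite moments and $R[\Phi]=\int R\,d\mu$ for every polynomial
  $R$. We have $\Phi=1-t\ell+\frac12(\E a^2)\ell^2+\cdots$, so
  $\int y^2d\mu\leq 2$.

  As a radial function, $\Phi=1-\E|f(z)|^2$. Parts~(2) and~(3) of
  Proposition~\ref{prop:form}, with $F=\beta\circ f$ and $F_1=f$, give
  $$
  |Q[\Phi]|^2\leq\E\left|Q\left[|f|^2\right]\right|^2\leq 4m\eta.
  $$
  By Proposition~\ref{prop:poly}(3) and H\"older's inequality, we get
  \begin{equation}\label{eq:integers}
    \int_{s\in[0,4]}\dist(s,\Z)\,d\mu\lesssim\varepsilon^{1/18}.
  \end{equation}

  We use this to bound the fourth derivative of $\Phi$ with respect to
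  $x=|z|^2$, for $1/2\leq x<1$. First suppose $s\in[0,4]$. Since
  $n\geq 20$, the series in~\eqref{eq:spherical} and its first four
  derivatives are bounded by $C$ on $[0,1]$. Therefore
  $$
  |\partial_x^4\varphi_y|\leq C\sum_{j=0}^4|s(s-1)\cdots(s-j+1)|\,(1-x)^{s-j}
  \leq C+\frac{C\dist(s,\Z)}{(1-x)^4}.
  $$
  Indeed, the $j$-th term is bounded if $s\geq j$, and its coefficient
  is at most $C\dist(s,\Z)$ if $s\leq j-\frac12$. In the remaining case
  we use $(1-x)^{s-j}\leq 1+(j-s)/(1-x)$.

  Now suppose $\re s\geq 4$. Let $\mathcal{P}$ be the fraction in the
  integral~\eqref{eq:spherical}, for $z=\sqrt x\,e_1$. We have
  $|\partial_x^j\log\mathcal{P}|\leq C(1-x)^{-j}$ for $1\leq j\leq 4$.
  The function $p\mapsto\int\mathcal{P}^p$ is convex and symmetric about
  $n/2$, hence it is decreasing on $[0,n/2]$. This gives
  $$
  |\partial_x^4\varphi_y|\leq\frac{C|s|^4}{(1-x)^4}\int_\Sp\mathcal{P}^4
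  \leq Cn^2y^2.
  $$

  We now fix $x=1-\varepsilon^{1/72}$. By~\eqref{eq:integers} and the
  last two estimates, $\partial_x^4\Phi\lesssim 1$ at that point.
  Restrict $f$ to the disk $\zeta\mapsto\zeta e_1$, and write
  $f=\sum\alpha_j\zeta^j$. By rotation invariance
  $\E\inn{\alpha_j}{\alpha_l}=0$ for $j\neq l$. Hence
  $\Phi=1-\sum\E|\alpha_j|^2x^j$, and there are similar series with
  non-negative terms for $\E|f'|^2$ and $\E|f''|^2$. Comparing
  coefficients, we see that at the point $\zeta=\sqrt x$
  \begin{equation}\label{eq:Z}
    \E Z^2\lesssim 1,\qquad\textrm{where }Z^2=1+|f'|^2+|f''|^2.
  \end{equation}

  Along the radius $0<\zeta<1$ we have
  $$
  a(\zeta)=e^{-2W}Y,\qquad Y=|f'|^2(1-|f|^2)+|\inn{f'}{f}|^2,
  $$
  where $W=W(\zeta e_1,0)$. We differentiate with respect to $\ell$ at
  $\zeta=\sqrt x$, and we set
  $$
  U=e^{-2W}\partial_\ell Y=\partial_\ell a+2a\,\partial_\ell W.
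  $$
  The image of the radius has relative speed $\sqrt a$, and it stays
  closer to the origin than the radius itself, so
  $|\partial_\ell D|\leq\sqrt a$. This gives
  $1-a\leq 2\partial_\ell W\leq 4$. We also have
  $|\partial_\ell a|\leq C$, by the Cauchy estimates after moving
  $\zeta$ and $f(\zeta)$ to the origin. The second expression for $U$
  then shows that $|U|\leq C$, and the first one shows that
  $|U|\leq C(1-x)Z^3$. Hence $|U|\leq C(1-x)^{2/3}Z^2$. The law of
  $a(\zeta)$ does not depend on $\zeta$, so $\E\,\partial_\ell a=0$ and,
  by~\eqref{eq:Z},
  $$
  \E\,a(1-a)\leq\E U\lesssim\varepsilon^{1/108}.
  $$
  The result follows from Proposition~\ref{prop:hodge}.
\end{pf}

\subsection{Values close to $1$}\label{sec:fine}

\begin{prop}\label{prop:fine}
  Let $\gamma=\varepsilon^{1/216}$. Then
  $\delta\lesssim\gamma^{1/2}\delta+\delta^2/\gamma$.
\end{prop}

\begin{pf}
  Consider the random variables
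  $$
  \nu=\kn{\sigma},\qquad\Xi=Q\left[(1-|z|^2)\,\sigma(z,z)\right].
  $$
  By Corollary~\ref{cor:coeff} and Lemma~\ref{lem:bounded}, we have
  \begin{equation}\label{eq:nu}
    \E\nu^2\lesssim\delta^2,\qquad\Xi\lesssim\nu.
  \end{equation}
  By~\eqref{eq:mean}, $\E\sigma(z,z)=-\delta\ell$, so
  Proposition~\ref{prop:poly}(4) gives
  \begin{equation}\label{eq:signal}
    \E\,\Xi=-\delta\,Q[\ell e^{-\ell}]=2\pi i\,\delta+\mathcal{O}(\varepsilon\delta).
  \end{equation}
  We claim that, at every point of $\Gamma\backslash G$,
  \begin{equation}\label{eq:pointwise}
    \mathbf{1}_{\nu\leq\gamma}\,\frac{|\Xi|^2}{2(n+m)}\leq\Ic(\sigma)+C^N\gamma\nu^2.
  \end{equation}
  Assume this for the moment. Taking means and using
  Proposition~\ref{prop:form}(2), we get
  $\E(\mathbf{1}_{\nu\leq\gamma}|\Xi|^2)\lesssim\gamma\delta^2$. On the
  other hand~\eqref{eq:nu} gives
  $\E(\mathbf{1}_{\nu>\gamma}|\Xi|)\lesssim\delta^2/\gamma$. Hence
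  $\E|\Xi|\lesssim\gamma^{1/2}\delta+\delta^2/\gamma$, and the
  proposition follows from~\eqref{eq:signal}.

  We now prove~\eqref{eq:pointwise}. Since $|\kappa|$ and $|\kappa_0|$
  are at most $|z||w|$, the Cauchy estimates show that
  $\kn{\Psi(\kappa,\kappa_0)}\lesssim 1$ for every fixed holomorphic
  function $\Psi$ on the unit bidisk. In particular $\nu\lesssim 1$. Let
  $\Theta=\kappa-\kappa_0$. Both $\Theta/\sigma$ and
  $(\sigma-\Theta/(1-\kappa_0))/\Theta^2$ have the form
  $\Psi(\kappa,\kappa_0)$, so~\eqref{eq:algebra} gives
  \begin{equation}\label{eq:theta}
    \kn{\Theta}\lesssim\nu,\qquad
    \left\|\sigma-\frac{\Theta}{1-\kappa_0}\right\|_*\lesssim\nu^2.
  \end{equation}

  If $\nu=0$, both sides of~\eqref{eq:pointwise} vanish. If
  $\nu>\gamma$, we use Proposition~\ref{prop:form} and the fact that
  $\varepsilon^{1/6}\leq\gamma^3$ to get
  $$
  0\leq\Ic(k)=\Ic(\sigma)+2\Ic(k_0,\sigma)+\Ic(k_0)
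  \leq\Ic(\sigma)+C^N\gamma^3\leq\Ic(\sigma)+C^N\gamma\nu^2.
  $$

  Finally suppose $0<\nu\leq\gamma$. We will magnify $\sigma$ by the
  factor $\tau=\gamma/\nu\geq 1$. Write $f(z)=Jz+\hat f(z)$, where $J$
  is the differential of $f$ at $0$, and set
  $$
  v(z)=\tfrac12(J^*Jz-z)+J^*\hat f(z)\in\C^n.
  $$
  Then
  $$
  \Theta=\inn{v(z)}{w}+\inn{z}{v(w)}+\inn{\hat f(z)}{\hat f(w)}.
  $$
  Let $v_j$ be the part of $v$ of degree $j$. Then $\inn{v_j(z)}{w}$ is
  equal to $\Theta_{j1}$ if $j\geq 2$, and to $\Theta_{11}/2$ if $j=1$.
  Hence $\|v_j\|_{L^2(\Sp)}\leq\sqrt n\,\|\Theta\|$ for $j\leq 2N$, and
  hypercontractivity gives
  \begin{equation}\label{eq:v}
    \|v_j\|_{L^4(\Sp)}\lesssim\nu\qquad(j\leq 2N).
  \end{equation}
  Consider the holomorphic map
  $$
  F(z)=\Big(\beta(z)+\tau\,d\beta_z(v(z)),\ \
  \sqrt\tau\,\hat f(z)\otimes\bigoplus_{j\geq 0}z^{\otimes j}\Big).
  $$
  By~\eqref{eq:beta}, the kernel $k_\tau=\inn{F(z)}{F(w)}$ is given by
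  $$
  k_\tau=k_0+\frac{\tau\,\Theta}{1-\kappa_0}
  +\tau^2\left(\frac{\inn{v(z)}{v(w)}}{1-\kappa_0}
  +\frac{\inn{v(z)}{w}\inn{z}{v(w)}}{(1-\kappa_0)^2}\right).
  $$
  By~\eqref{eq:theta} and~\eqref{eq:v} we have
  $k_\tau=k_0+\tau\sigma+k'$, where $\kn{\tau\sigma}=\gamma$ and
  $\kn{k'}\lesssim\tau^2\nu^2=\gamma^2$. Parts~(1),~(2) and~(4) of
  Proposition~\ref{prop:form} then give
  \begin{equation}\label{eq:upper}
    \Ic(k_\tau)\leq\tau^2\Ic(\sigma)+C^N\gamma^3.
  \end{equation}
  The map $F_1=(z+\tau v,\sqrt\tau\hat f)$ is the projection of $F$ to a
  subspace of dimension $n+m$, and
  $$
  |F_1|^2=|z|^2+\tau\Theta(z,z)+\tau^2|v|^2.
  $$
  We have $Q[|z|^2]=-Q[e^{-\ell}]=\mathcal{O}(\varepsilon)$, so
  \eqref{eq:theta} and~\eqref{eq:v} give
  $Q[|F_1|^2]=\tau\Xi+\mathcal{O}(\gamma^2)$. By
  Proposition~\ref{prop:form}(3),
  \begin{equation}\label{eq:lower}
    \Ic(k_\tau)\geq\frac{\tau^2|\Xi|^2}{2(n+m)}-C^N\gamma^4.
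  \end{equation}
  Comparing~\eqref{eq:upper} with~\eqref{eq:lower} and dividing by
  $\tau^2=\gamma^2/\nu^2$, we get~\eqref{eq:pointwise}.
\end{pf}

\subsection{Proof of Theorem~\ref{thm:gap}}\label{sec:end}

Proposition~\ref{prop:coarse} says that $t\delta\lesssim\gamma^2$. If
$t\leq 1/2$, this gives $t\leq(CL^{-1/108})^N$. If $t\geq 1/2$, it
gives $\delta\lesssim\gamma^2$, and Proposition~\ref{prop:fine} then
shows that $\delta\leq(CL^{-1/432})^N\delta$.

Since $C$ does not depend on $L$, we can fix $L$ such that
$CL^{-1/432}\leq 1/2$. For all large $n$ and all $m\leq 2^N$, we
conclude that either $t\leq 2^{-N}$ or $\delta=0$. In the second case
the differential of $f$ at $0$ is an isometry, so $f$ is linear by
Parseval's formula. The theorem follows with
$c=\frac19e^{-L}\log 2$.\cqfd

\section{Applications}\label{sec:applications}

From now on $f$ denotes the equivariant map itself, rather than the
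random map $f^g$.

\subsection{Discrete representations}

The following is a version of the standard comparison between drift and
volume growth.

\begin{lem}\label{lem:growth}
  Let $\rho:\Gamma\to PU(m,1)$ have finite kernel and discrete image,
  and let $f:\B^n\to\B^m$ be holomorphic and $\rho$-equivariant. Then
  $t(f)\geq n/(2m)$.
\end{lem}

\begin{pf}
  Choose a compact set $K\subset\B^n$ whose image in $X$ has at least
  $7/8$ of the volume. Pick $\Gamma g\in\Gamma\backslash G$ at random,
  and independently pick $w$ uniformly in the ball of radius $R$ about
  $0$. The images of $g0$ and $gw$ are both uniformly distributed in
  $X$, and $\E D(0,w)\leq tR$ by~\eqref{eq:mean}. Hence, with
  probability at least $1/4$, we have
  $$
  g0\in\Gamma K,\qquad gw\in\Gamma K,\qquad\ell(f(g0),f(gw))\leq 2tR.
  $$
  Fix a $g$ for which this holds for at least a quarter of the points
  $w$. We may assume $g0\in K$.

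  The volume of a ball of large radius $R$ in $\B^n$ is comparable to
  $e^{nR}$. Therefore at least $c_1e^{nR}$ elements $h\in\Gamma$ are
  such that $hK$ contains one of these points $gw$, and they all
  satisfy $\dist(f(0),\rho(h)f(0))\leq 2tR+c_2$. Here the $c_j$ are
  positive and independent of $R$. Since $\rho$ has finite kernel and
  discrete image, at most $c_3e^{2mtR}$ elements can satisfy this
  inequality. We conclude by letting $R$ tend to infinity.
\end{pf}

If $m\leq e^{cn}$ then $n/(2m)>e^{-cn}$, so Theorem~\ref{thm:gap} shows
that the map in Lemma~\ref{lem:growth} is totally geodesic. This proves
Corollary~\ref{cor:maps}, since in both cases the representation has
finite kernel and discrete image.

We now prove Theorem~\ref{thm:main}. We use the following result, which
is due to Siu, Sampson and Corlette for cocompact lattices
(see~\cite{corlette}), and to Koziarz and Maubon in general (Theorem~B
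and section~2 of~\cite{km}). If $\Gamma'\subset PU(n,1)$ is a
torsion-free lattice, $n\geq 2$, and $\rho:\Gamma'\to PU(m,1)$ has no
fixed point on the ideal boundary, then there is a $\rho$-equivariant
harmonic map $f:\B^n\to\B^m$ of finite energy. Moreover $f$ is
holomorphic or antiholomorphic as soon as its real rank is at least $3$
at some point.

Let $\Gamma'\subset\Gamma$ be a torsion-free normal subgroup of finite
index. The restriction of $\rho$ to $\Gamma'$ is faithful. A discrete
group that fixes an ideal point is virtually nilpotent, so the above
result applies and gives a harmonic map $f$. It induces a homotopy
equivalence from $X'=\Gamma'\backslash\B^n$ to
$\rho(\Gamma')\backslash\B^m$. Now $X'$ is the complement of a finite
set in a projective variety~\cite{mok}, so it contains a compact complex
surface, and $\omega^2$ is non-zero in $H^4(X',\R)$. It follows that $f$
has rank at least $4$ somewhere. After composing with complex
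conjugation if necessary, $f$ is holomorphic, hence it is a totally
geodesic isometric embedding by Lemma~\ref{lem:growth} and
Theorem~\ref{thm:gap}.

The ideal boundary of $f(\B^n)$ is the limit set of the normal subgroup
$\rho(\Gamma')$, so $\rho(\Gamma)$ preserves $f(\B^n)$. This gives a
homomorphism $\Gamma\to PU(n,1)$ which is the inclusion on $\Gamma'$.
Since $\Gamma'$ is normal and has trivial centralizer, it is the
inclusion on all of $\Gamma$. Hence $f$ is $\rho$-equivariant, and the
proof of Theorem~\ref{thm:main} is complete.

\subsection{Subgroups with free quotients}

We finish with the proof of Corollary~\ref{cor:large}. Let
$X_H=H\backslash\B^n$. The free quotient of $H$ gives two independent
classes in $H^1(X_H,\R)$ with vanishing cup product. By the isotropic
subspace theorem~\cite{catanese}, there is a holomorphic map $p$ from
$X_H$ onto a curve $\Sigma$ of genus $g\geq 2$. Its lift
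$\B^n\to\B^1$ has normalized Toledo invariant $t\leq e^{-cn}$, by
Theorem~\ref{thm:gap}.

Let $h$ be a non-constant meromorphic function on $\Sigma$ of degree at
most $2g-2$. By the Gauss-Bonnet formula, the integral of
$\omega^{n-1}$ over the polar divisor of $h\circ p$ is at most
$Ct\int_{X_H}\omega^n$. For a generic $b\in\C$, the norm of
$h\circ p-b$ under the covering $X_H\to X$ is a non-constant meromorphic
function $h_1$ on $X$, whose polar divisor $Y$ satisfies
$$
\int_Y\omega^{n-1}\leq Ct\,[\Gamma:H]\int_X\omega^n.
$$
We now use the balancing argument of Hersch~\cite{hersch}. See $h_1$ as
a map to the unit sphere in $\R^3$, and compose it with a M\"obius
transformation so that its three coordinates have mean zero on $X$.
These coordinates belong to $W^{1,2}(X)$, the sum of their squares is
$1$, and the sum of their Dirichlet integrals for the measure $\omega^n$
is at most $Cn\int_Y\omega^{n-1}$. Therefore
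$\lambda_1(X)\leq Cn\,e^{-cn}[\Gamma:H]$, as required.

\begin{thebibliography}{99}

\bibitem{bonifacio} J.~Bonifacio. Bootstrap bounds on closed hyperbolic
  manifolds. \emph{JHEP} 02 (2022), 025.

\bibitem{bi} M.~Burger and A.~Iozzi. Bounded cohomology and deformation
  rigidity in complex hyperbolic geometry. arXiv:math/0505069.

\bibitem{cao-mok} H.-D.~Cao and N.~Mok. Holomorphic immersions between
  compact hyperbolic space forms. \emph{Invent. Math.} 100 (1990),
  49--61.

\bibitem{catanese} F.~Catanese. Moduli and classification of irregular
  Kaehler manifolds (and algebraic varieties) with Albanese general type
  fibrations. \emph{Invent. Math.} 104 (1991), 263--289.

\bibitem{corlette} K.~Corlette. Flat $G$-bundles with canonical metrics.
  \emph{J. Differential Geom.} 28 (1988), 361--382.

\bibitem{dm} P.~Deligne and G.~D.~Mostow. Monodromy of hypergeometric
  functions and non-lattice integral monodromy. \emph{Publ. Math.
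  IH\'ES} 63 (1986), 5--89.

\bibitem{deraux} M.~Deraux. On subgroups of finite index in complex
  hyperbolic lattice triangle groups. arXiv:2207.07373.

\bibitem{dpp} M.~Deraux, J.~R.~Parker and J.~Paupert. New non-arithmetic
  complex hyperbolic lattices. \emph{Invent. Math.} 203 (2016),
  681--771.

\bibitem{gwz} E.~Gevorgyan, H.~Wang and A.~Zimmer. A rigidity result for
  proper holomorphic maps between balls. arXiv:2305.18590.

\bibitem{gm} W.~M.~Goldman and J.~J.~Millson. Local rigidity of discrete
  groups acting on complex hyperbolic space. \emph{Invent. Math.} 88
  (1987), 495--520.

\bibitem{gromov} M.~Gromov. K\"ahler hyperbolicity and $L_2$-Hodge
  theory. \emph{J. Differential Geom.} 33 (1991), 263--292.

\bibitem{hersch} J.~Hersch. Quatre propri\'et\'es isop\'erim\'etriques
  de membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris}
  270 (1970), 1645--1648.

\bibitem{hpsswz} K.~Huang, J.~Park, A.~Skenderi, J.~A.~Srimurthy, R.~Wen
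  and A.~Zimmer. Rigidity of proper holomorphic maps between balls with
  H\"older boundary regularity. arXiv:2602.05795.

\bibitem{janson} S.~Janson. \emph{Gaussian Hilbert spaces}. Cambridge
  University Press, 1997.

\bibitem{jm} D.~Johnson and J.~J.~Millson. Deformation spaces associated
  to compact hyperbolic manifolds. In \emph{Discrete groups in geometry
  and analysis}, Progr. Math. 67 (1987), 48--106.

\bibitem{km} V.~Koziarz and J.~Maubon. Harmonic maps and representations
  of non-uniform lattices of $PU(m,1)$. \emph{Ann. Inst. Fourier} 58
  (2008), 507--558. arXiv:math/0309193.

\bibitem{kmp} P.~Kravchuk, D.~Maz\'a\v{c} and S.~Pal. Automorphic
  spectra and the conformal bootstrap. arXiv:2111.12716.

\bibitem{mazac} D.~Maz\'a\v{c}. Analytic bounds and emergence of
  AdS$_2$ physics from the conformal bootstrap. \emph{JHEP} 04 (2017),
  146.

\bibitem{mok} N.~Mok. Projective algebraicity of minimal
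  compactifications of complex-hyperbolic space forms of finite volume.
  In \emph{Perspectives in analysis, geometry, and topology}, Progr.
  Math. 296 (2012), 331--354.

\bibitem{monod} N.~Monod. Notes on functions of hyperbolic type.
  arXiv:1807.04157.

\bibitem{mostow} G.~D.~Mostow. On a remarkable class of polyhedra in
  complex hyperbolic space. \emph{Pacific J. Math.} 86 (1980), 171--276.

\bibitem{rudin} W.~Rudin. \emph{Function theory in the unit ball of
  $\C^n$}. Springer, 1980.

\bibitem{wolf} J.~A.~Wolf. \emph{Harmonic analysis on commutative
  spaces}. American Mathematical Society, 2007.

\bibitem{yue} C.~Yue. Dimension and rigidity of quasi-Fuchsian
  representations. \emph{Ann. of Math.} 143 (1996), 331--355.

\end{thebibliography}

\end{document}
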